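# Reflection theorems of Ohno–Nakagawa type over every global field, including characteristic 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a reflection theorem for pairs of quadratic forms in any odd number of variables, for every invariant lattice, over every global field. The principal case is characteristic $2$. There quadratic forms and symmetric bilinear forms are different spaces, stabilizers need not be reduced, and there are infinitely many invariant lattices. Two further identities appear in this characteristic: a third space of forms reflects to itself, and in an even number of variables reflection becomes a permutation of the rational orbits. Over number fields the theorem contains several conjectures of O'Dorney. No machine computation is used.

## 1. Introduction

### 1.1. Results on pairs of ternary quadratic forms

Let $K$ be a global field, and let $S$ be a finite set of places containing the archimedean ones. The resolvent of a pair of symmetric $3\times3$ matrices is the determinant of their pencil. The resolvent of a pair of ternary quadratic forms is the half-discriminant $4\det$ of their pencil. This is an integer polynomial in the coefficients, so it makes sense in characteristic $2$.

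**Theorem 1.1.** *Suppose $S\neq\emptyset$. Let $f$ be a separable binary cubic form over $\mathcal O_S$, with $d_v$ irreducible factors over $K_v$. Count $\mathrm{SL}_3(\mathcal O_S)$-orbits with resolvent $f$, each divided by the order of its stabilizer, as follows:*

- *$h_{\rm sym}(f)$ counts pairs of symmetric matrices;*
- *$h^+_{\rm quad}(f)$ counts pairs of quadratic forms with a common zero in $\mathbb P^2(K_v)$ for each $v\in S$.*

*Then, in every characteristic,*
$$h_{\rm sym}(f)=\prod_{v\in S}2^{d_v-1}\cdot h^+_{\rm quad}(f).$$

The first identity of this kind, for binary cubic forms, was found by Ohno [Oh] and proved by Nakagawa [N1]. Pairs of ternary quadratic forms parametrize quartic rings with a cubic resolvent over any base [B, Wo]. For $\mathcal O_S=\mathbb Z$, Theorem 1.1 belongs to a conjecture of Nakagawa [N2] proved by O'Dorney [O2, Theorem 1.1]. His proof covers number fields unramified at $2$. For other number fields it depends on identities checked by a Monte Carlo method.

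The framework of [O1, O2] requires étale stabilizers of order prime to the characteristic, and so excludes characteristic $2$. Among function fields, however, this is the only characteristic in which the two kinds of forms differ.

### 1.2. Results on $2\times n\times n$ boxes

We write binary forms as polynomials in $t$, and put $P=Kt+K$.

**Definition 1.2.** Let $a,b\in K$ satisfy $ab=2$. In characteristic $2$ take $a,b\in\{0,1\}$. A *box* $x$ of size $n$ and *type* $(a,b)$ consists of a quadratic map $x(e)$ and a symmetric bilinear map $x(e,e')$ on $K^n$, both with values in $P$, such that
$$x(e+e')=x(e)+x(e')+a\,x(e,e'),\qquad x(e,e)=b\,x(e).$$

The values $x(e_i)$ and $x(e_i,e_j)$ for $i<j$ are free coordinates. Type $(1,2)$ gives pairs of quadratic forms, and type $(2,1)$ gives pairs of symmetric matrices. Characteristic $2$ also allows the type $(0,0)$.

For a matrix of size $n$, write $\delta=(-1)^{\lfloor n/2\rfloor}\det$. For odd $n$, the *resolvent* of $x$ is $b^{-1}\delta\big(x(e_i,e_j)\big)$. The division can be done formally, because a symmetric matrix of odd size with zero diagonal has determinant divisible by $2=ab$.

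A *lattice* will be a family of $\mathcal O_v$-lattices for $v\notin S$, almost all standard. It is thus a projective $\mathcal O_S$-module or, if $S=\emptyset$, a vector bundle on a complete curve. Fix lattices $M,N$ in $P$ with
$$aN\subseteq M,\qquad bM\subseteq N.$$
A box is *integral* on a lattice $E$ in $K^n$ if $x(e)\in M$ and $x(e,e')\in N$ for all $e,e'\in E$. Define the ideal $\nu$ by $\det M=\nu\det N$. Then $\nu N$ is the dual of $N$ relative to $M$, so $(M,\nu N)$ is admissible for the type $(b,a)$.

For an ideal $\mathfrak e$, consider the pairs $(x,E)$ such that $x$ has resolvent $f$, $\det E=\mathfrak e$, and $x$ is integral on $E$. Let $h^{a,b}_{M,N,\mathfrak e}(f)$ count their $\mathrm{SL}_n(K)$-orbits, each divided by the order of its stabilizer. When $S\ne\emptyset$, this is a count of $\mathrm{SL}(E)$-orbits for a single $E$. A superscript $+$ requires $x$ to lie, at each $v\in S$, in the base orbit defined in §2.1.

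**Theorem 1.3 (O-N over every global field).** *Let $n=2r+1$, and let $f$ be a separable binary form of degree $n$. If $b=0$, assume $S=\emptyset$. Then*
$$h^{a,b}_{M,N,\mathfrak e}(f)=\prod_{v\notin S}|\nu|_v^{\,r}\ \prod_{v\in S}\frac{2^{d_v-1}}{|b|_v^{2r}}\cdot h^{b,a,+}_{M,\nu N,\nu^r\mathfrak e}(f).$$

Theorem 1.1 is the case $n=3$, $(a,b)=(2,1)$, $M=N$. Over a complete curve with $M=N$ there is no constant at all: pairs of quadratic forms and pairs of symmetric bilinear forms have equal class numbers. Over number fields, the case $M=N$ gives [O2, Conjecture 1.10]. General $M,N$ give the conjectures on doubly traced forms in [O2, §1.6].

For even $n$ we obtain an identity between individual rational orbits. Put $L=K[t]/(f)=K[\theta]$. For $\alpha\in L^\times$, let $\tau(\alpha)$ be the pair of symmetric bilinear forms $\operatorname{Tr}\big(\alpha(t-\theta)ee'\big)$ on $L$.

**Theorem 1.4.** *Suppose that $\operatorname{char}K=2$, that $f$ is a separable polynomial of even degree, and that $M\subseteq N$. Let $h(\alpha)$ be the number of lattices in $L$ on which $\tau(\alpha)$ is integral with determinant $\mathfrak e^2(\det M)f$. Then*
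$$h(\alpha)=h\big(\alpha f'(\theta)\big).$$

For a monogenic maximal order, this reflects the fact that the different is a square in characteristic $2$; compare [Mu].

**Remark 1.5.** For $n\ge3$, every $\mathrm{SL}_n(\mathcal O_v)$-invariant lattice of boxes comes from a pair $(M,N)$. Indeed, let $D_{ij}x$ be the change in $x$ when $e_j$ is replaced by $e_j+e_i$. The boxes $D_{13}D_{12}x$ and $D_{32}D_{12}x$ are each concentrated in one coordinate, equal to $b\,x(e_1)$ and $a\,x(e_1,e_3)$ respectively. Modulo such boxes, $D_{ij}$ copies row $i$ to row $j$, drops its $(i,j)$ entry, and clears everything else. Applying $D_{12},D_{23},\dots$ in turn separates the coordinates. We do not treat congruence conditions beyond these lattices.

### 1.3. Methods

As in [O1], Poisson summation on adelic cohomology reduces Theorem 1.3 to a local identity. In characteristic $2$ the relevant duality is Cartier duality of the Tate–Oort groups of order $2$ [TO], which exchanges $a$ and $b$.

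We first prove the local identity in characteristic different from $2$, with no restriction on ramification. Weil's Gauss sums [We] relate boxes of different sizes. For even size, this lets us enlarge a box at random until its resolvent is as simple as possible, and Poonen's squarefree sieve [P] controls the process. For odd size we use a Kronecker block, in the shape of matrix that appears in [BSW, SSSW].

We then approximate a local field of characteristic $2$ by highly ramified $2$-adic fields, following the idea of Deligne [D] and Kazhdan [K]. This requires a normal form, a pairing and a measure that all survive the limit $2\to0$.

### 1.4. Structure and notation

Section 2 constructs these three objects and makes the reduction to local fields. Sections 3–5 treat characteristic different from $2$, and Section 6 takes the limit.

For a nonarchimedean local field, $\mathcal O$, $\pi$ and $q$ denote the valuation ring, a uniformizer and the order of the residue field. A *test function* is locally constant with compact support. We write $x[\gamma]$ for the pullback of a box by a matrix $\gamma$. Coordinates on $P$ are chosen so that the leading coefficient $f_0$ of $f$ is nonzero. We often use Euler's identities:
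$$\operatorname{Tr}\big(\theta^j/f'(\theta)\big)=0\quad(0\le j\le n-2),\qquad \operatorname{Tr}\big(\theta^{n-1}/f'(\theta)\big)=1/f_0.$$

## 2. Global-to-local reduction

### 2.1. The orbits

Let $n=2r+1$, and let $K$ be any field. For $c\in K$, let $T_c\subset L$ be the zero set of the polynomial
$$F_c(z)=c^{-1}\big(N_{L/K}(1+cz)-1\big),$$
with group law $z*z'=z+z'+czz'$. It is the norm-one torus if $c\neq0$ and the trace-zero hyperplane if $c=0$. Since $(1+bz)^2=1+b^2(z^2+az)$, there is a homomorphism
$$\phi:T_b\to T_{b^2},\qquad \phi(z)=z^2+az.$$
Let $H^0_{a,b}$ and $H^1_{a,b}$ be its kernel and cokernel on $K$-points.

For $u\in T_{b^2}$, define the box $x_u$ by writing
$$b^{-1}\operatorname{Tr}\frac{(1+b^2u)(t-\theta)ee'}{f'(\theta)}$$
in the basis $1,\dots,\theta^{r-1},\,bf_0\theta^r,\dots,bf_0\theta^{2r}$. By Euler's identities, the coordinates of $x_u$ are polynomials in $b$ and $u$, so $x_u$ is also defined when $b=0$. Its resolvent is $f$. The matrix $m_z$ of multiplication by $1+bz$ in this basis is likewise polynomial, and
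$$x_u[m_z]=x_{u*\phi(z)}.$$

The orbit of $x_0$ is the *base orbit*. The box $x_0$ vanishes on an $r$-dimensional subspace. For pairs of ternary quadratic forms, the base orbit is the one with a common zero.

**Lemma 2.1.** *Every box with resolvent $f$ is $x_u[\gamma]$ for some $u\in T_{b^2}(K)$ and $\gamma\in\mathrm{SL}_n(K)$. The elements of $\mathrm{SL}_n(K)$ carrying $x_u$ to $x_{u'}$ are the $m_z$ with $z\in T_b(K)$ and $u*\phi(z)=u'$. The map $(\gamma,f,u)\mapsto x_u[\gamma]$ is smooth.*

For the type $(1,0)$, this is a version of the normal form of Dolgachev and Duncan [DD].

*Proof.* Suppose $b\ne0$, and write the bilinear part as $tA-B$. A cyclic vector for $A^{-1}B$ identifies it with $b^{-1}\tau(\alpha/f'(\theta))$, where $N\alpha=d^2$ and $d^{-1}$ is the determinant of the identification. Rescaling the vector by $\alpha^r/d$ makes $d=1$. An isomorphism between two such boxes is $L$-linear, hence is a multiplication. The construction also works over the dual numbers, which gives smoothness.

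Suppose $b=0$. The bilinear part is alternating, and $f=x(p)$, where $p(t)$ is its vector of sub-Pfaffians. Since $f$ is separable, $p$ vanishes nowhere on $\mathbb P^1$. By the classification of alternating pencils [Sc], the bilinear part is a single Kronecker block. Thus there is a basis $e_0,\dots,e_{r-1},w_0,\dots,w_r$ whose only nonzero products are
$$x(e_i,w_i)=t,\qquad x(e_i,w_{i+1})=1.$$

An automorphism of this block multiplies $p=\sum t^jw_j$ by a scalar, which can be arbitrary and equals its determinant. The automorphisms of determinant $1$ are the maps $e_i\mapsto e_i+\sum_jc_{i+j}w_j$. They form a vector space of dimension $2r$. The linear map $z\mapsto m_z-1$ on $L$ has kernel $K$, so these automorphisms are exactly the $m_z$ with $z\in T_0$.

We may therefore assume that $x$ and $x_0$ have the same bilinear part. The equation $f=\sum t^{2j}x(w_j)$ determines the $x(w_j)$. The remaining coordinates of $x_u$ are the numbers $\operatorname{Tr}(u\theta^j/f'(\theta))$ for $0\le j<2r$, and these are linear coordinates on $T_0$. This proves the first two assertions.

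The same computation shows that the stabilizer of the block in $\mathfrak{sl}_n$ has dimension $2r$. Alternating pencils form a space of dimension $n^2-n=\dim\mathfrak{sl}_n-2r$, so the orbit map of the block is smooth. The argument therefore again works over the dual numbers. ∎

### 2.2. The pairing and the measure

Over a local field, suppose that $(1+b^2u)(1+a^2u')\ne0$. Then the conic
$$uX^2+u'Y^2=Z^2+XY+aXZ+bYZ \tag{2.1}$$
is smooth. Put $\langle u,u'\rangle=1$ if it has a rational point, and $-1$ otherwise. This is a familiar symbol in each case.

- If $ab\ne0$, it is the Hilbert symbol $(1+b^2u,\,1+a^2u')$. To see this, substitute $(aX,\,bY,\,aX+bY+2Z)$ in the usual conic.
- For the type $(1,0)$, it is the Artin–Schreier symbol $[u,1+u')$. The type $(0,1)$ is symmetric.
- For the type $(0,0)$, it is $[uu',u')=(-1)^{\operatorname{Tr}\operatorname{res}(u\,du')}$, by Schmid's formula [Se, XIV, §5].

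Let $K$ be local, and multiply these symbols over the field factors of $L$. Since $n$ is odd, $H^1_{a,b}$ is a direct summand of the corresponding group for $L$, orthogonal to the contribution of $K$. So $H^1_{a,b}$ and $H^1_{b,a}$ are Pontryagin dual.

Give $T_c$ the Haar measure $|dz/dF_c|$, using the power basis of $L$. Define a measure $\mu$ on $H^1_{a,b}$ by
$$\int_{T_{b^2}}\Phi=\int_{H^1_{a,b}}\int_{T_b}\Phi\big(u*\phi(z)\big)\,dz\,d\mu(u), \tag{2.2}$$
and put $\hat g(u')=\int g(u)\langle u,u'\rangle\,d\mu(u)$. Let $d$ be the number of field factors of $L$. The definition gives the following values.

- If $a\ne0$, each point has mass $|a|^{2r}/2^{d-1}$.
- If $ab\neq0$, then $\#H^1=2^{2d-2}|2|^{-2r}$, so this mass equals $|a/b|^r(\#H^1)^{-1/2}$.
- If $b\ne0$, the total mass is $2^{d-1}|b|^{-2r}$.
- In characteristic $2$, the integral classes have mass $1$. These are the classes of $u\in\mathcal O_L$ with $1+b^2u\in\mathcal O_L^\times$. Their annihilator consists of the integral classes of the opposite type.

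**Lemma 2.2.** *For a global field $K$ and a test function $G$ on the restricted product of the local groups $H^1_{a,b}$,*
$$\frac1{\#H^0_{a,b}}\sum_{u\in H^1_{a,b}}G(u)=\frac1{\#H^0_{b,a}}\sum_{u'\in H^1_{b,a}}\hat G(u').$$

*Proof.* The global classes on the two sides are discrete, and each group is the annihilator of the other. Except for the type $(0,0)$, this is class field theory. For that type, write $u=u_0^2+su_1^2$ with $s$ a separating variable. The pairing is then given by $\operatorname{res}(u_1u_1'\,ds)$, so the assertion is the usual self-duality of the adeles. Poisson summation now gives the formula up to a positive constant.

In characteristic different from $2$, and for the type $(0,0)$, the two groups coincide and the product measure is self-dual. The constant is therefore $1$.

For the remaining two types, take for $G$ the indicator function of the integral classes. For a connected curve $Y$, there are $\#(\operatorname{Pic}Y/2)$ unramified Artin–Schreier classes and $\#\operatorname{Pic}Y[2]$ square classes with even divisor. Their ratio is $2$. Applying this to the field factors of $L$, and dividing by the case of $K$, gives the ratio $\#H^0_{1,0}$. Since $H^0_{0,1}$ is trivial, the constant is again $1$. ∎

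### 2.3. Reducing the theorems to a local theorem

Let $K$ be a nonarchimedean local field. Let $g^{a,b}_{M,N,\mathfrak e}(u)$ be the number of lattices of determinant $\mathfrak e$ on which $x_u$ is integral. By Lemma 2.1 and the properness of $\phi$, this is a test function on $H^1_{a,b}$.

**Theorem 2.3 (Local O-N).** *In every characteristic,*
$$\widehat{g^{a,b}_{M,N,\mathfrak e}}=|\nu|^r\,g^{b,a}_{M,\nu N,\nu^r\mathfrak e}.$$

*Proof of Theorem 1.3.* For almost all $v$, Lemma 2.1 applies over the residue field and lifts to $\mathcal O_v$ by smoothness. Moreover, $z$ is integral when $\phi(z)$ is. So the local count $g_v$ is the indicator function of the integral classes for almost all $v$.

Take $G=\prod_{v\notin S}g_v$, with the constant function $1$ at the places of $S$. By the orbit–stabilizer formula, the left side of Lemma 2.2 is $h^{a,b}_{M,N,\mathfrak e}(f)$. At $v\in S$, the transform of $1$ is $2^{d_v-1}|b|_v^{-2r}$ times the indicator function of the base orbit. Theorem 2.3 gives the other transforms. ∎

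## 3. Gauss sums of pairs of boxes

In Sections 3–5, $K$ is a nonarchimedean local field of characteristic different from $2$. All types are then equivalent, and we use the type $(2,1)$. Thus a box is a symmetric matrix $x=tA-B$, and $M\subseteq N\subseteq\frac12M$. Let $V_n$ be the space of boxes, and let $\mathbf 1_{M,N}$ be the indicator function of those integral on $\mathcal O^n$.

### 3.1. Weil indices

Fix an unramified additive character $\psi$. Let $\gamma(Q)$ be the Weil index of $\psi\circ Q$. For a form over $L$, let $\gamma_L$ denote the index of its trace. The index is a character of the Witt group, and
$$\gamma_L(\alpha\beta)\gamma_L(1)=\gamma_L(\alpha)\gamma_L(\beta)(\alpha,\beta)_L$$
by [We]. It follows that
$$\gamma_L(\alpha Q)=(\alpha,\delta Q)_L\,\gamma_L(Q)\qquad\text{when }\dim Q\text{ is even}. \tag{3.1}$$

Put $H_f=L^\times/L^{\times2}$. We have $\sum_{\alpha\in H_f}\gamma_L(\alpha)=(\#H_f)^{1/2}$. Indeed, it suffices to treat a field with an unramified character. There the integral of $\psi(y)|y|^{-1/2}$ over a large ball equals $1$, and splitting it into square classes gives $\frac12|2|^{1/2}\sum\gamma(\alpha)$.

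Suppose $\deg f$ is even. By Euler's identities, the form $\operatorname{Tr}(e^2/f'(\theta))$ is hyperbolic, so
$$\gamma_L(f'(\theta))=1. \tag{3.2}$$

**Definition 3.1.** A function on $H_f$ is *balanced* if it is a linear combination of characters $(\kappa,\cdot)_L$ with $\gamma_L(\kappa f'(\theta))=1$.

Checking on characters shows that a balanced function $g$ satisfies
$$\sum_{\beta\in H_f}\gamma_L(\alpha\beta)\,g(\beta)=(\#H_f)^{1/2}\,g\big(\alpha f'(\theta)\big). \tag{3.3}$$

### 3.2. An integral formula

Fix $c_0\in K^\times$. For even $n$ and a $\mathrm{GL}_n(\mathcal O)$-invariant test function $\Phi$ on $V_n$, put
$$g_\Phi(f,\alpha)=\sum_E\Phi\big(\tau(\alpha)|_E\big).$$
The sum is over the lattices $E\subset L$ on which $\tau(\alpha)$ has determinant in $c_0\mathcal O^\times f$. This function is unchanged when $f$ is multiplied by a unit.

We write $k$ for a second form, of even degree $m\ge n$, and $L'=K[\xi]$ for its algebra. The usual change of variables gives
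$$\int_{V_m}\Psi(y)F(y)\,dy=C\int\fr\!\!\,\frac{1}{\#\mu_2(L')}\sum_{\beta\in H_k}g_\Psi(k,\beta)F(k,\beta)\,dk. \tag{3.4}$$
Here $F$ is invariant under matrices of unit determinant, and $F(k,\beta)$ is its value on a box of class $\beta$ with determinant in $c_0\mathcal O^\times k$. The Jacobian is a constant $C>0$, as one checks on diagonal boxes over a splitting field.

**Lemma 3.2.** *If $f$ is separable of degree $n\le m$, then $R(y)=|\operatorname{Res}(f,\delta y)|$ has $R^{-1/2}$ locally integrable on $V_m$.*

*Proof.* By homogeneity it suffices to integrate over $\Lambda=V_m(\mathcal O)$. Let $g(y)$ count the lattices of volume $1$ on which $y$ has integral entries. By (3.4) and Cauchy–Schwarz, it suffices to show, for some $\epsilon>0$, that
$$\int_{k\text{ integral}}|\operatorname{Res}(f,k)|^{\epsilon-1}dk<\infty\qquad\text{and}\qquad\int_\Lambda g\,R^{-\epsilon}<\infty.$$

The first bound holds because $k\mapsto k(\theta)$ is a linear surjection onto $L$.

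The second integral is a sum over lattices. There are $O(q^{\sum_{i<j}|\lambda_i-\lambda_j|})$ lattices with elementary divisors $\pi^{\lambda_i}$, where $\sum\lambda_i=0$. For each, the boxes in $\Lambda$ that are integral on it have volume $q^{-\sum_{i\le j}|\lambda_i+\lambda_j|}$. Now
$$\sum_{i,j}\big(|\lambda_i+\lambda_j|-|\lambda_i-\lambda_j|\big)=2\int_0^\infty\Big(\sum_{|\lambda_i|>s}\operatorname{sgn}\lambda_i\Big)^2ds\ge0,$$
so
$$\sum_{i\le j}|\lambda_i+\lambda_j|\ge\sum_{i<j}|\lambda_i-\lambda_j|+\sum_i|\lambda_i|.$$
Hence the volumes, raised to a power slightly less than $1$, are summable. Small negative powers of a nonzero polynomial are locally integrable, so Hölder's inequality finishes the proof. ∎

For $x=tA-B\in V_n$ and $y=tA'-B'\in V_m$, put
$$x\wedge y=A\otimes B'-B\otimes A'.$$
This is a quadratic form of determinant $\pm\operatorname{Res}(\delta x,\delta y)$. If $x=\tau(\alpha)$ and $y=\tau(\beta)$, it is the trace of $\alpha\beta(\xi-\theta)e^2$ on $L\otimes L'$. Therefore
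$$\gamma(x\wedge y)=\gamma_L\big(-\alpha\,y(\theta)\big)=\gamma_{L'}\big(\beta\,x(\xi)\big). \tag{3.5}$$

Let $\hat\Psi$ be the Fourier transform on $V_m$ for the pairing $\psi(\operatorname{tr}(AB'-BA'))$. For $x\in V_n$, put $\Psi^\flat(x)=\hat\Psi(x\oplus0)$.

**Lemma 3.3.** *Let $\Psi$ be a $\mathrm{GL}_m(\mathcal O)$-invariant test function, and let $\delta x$ be separable. Then, with absolute convergence,*
$$\sum_{E\subset K^n}\operatorname{vol}(E)^m\,\Psi^\flat(x|_E)=C\int_{V_m}\frac{\gamma(x\wedge y)\,\Psi(y)}{|\operatorname{Res}(\delta x,\delta y)|^{1/2}}\,dy,$$
*where $C>0$ depends only on $K$, $n$ and $m$.*

*Proof.* We compute $\int\hat\Psi(x[h])\,dh$, over $n\times m$ matrices $h$, in two ways. Grouping the matrices by $E=h\mathcal O^m$ gives the left side, up to a constant.

Alternatively, restrict $h$ to a lattice and insert the definition of $\hat\Psi$. The inner integral is $\int\psi\big((x\wedge y)(h)\big)dh$. Its modulus is at most $|\det2(x\wedge y)|^{-1/2}$. As the lattice grows, it tends to $\gamma(x\wedge y)$ times this bound. Lemma 3.2 allows us to apply dominated convergence. The case in which $\hat\Psi$ is the indicator function of a large lattice gives absolute convergence. ∎

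For $n$ even and $s\ge n$, call $\Phi$ *$s$-balanced* if
$$\sum_{j\in\mathbb Z}q^{-js}g_\Phi(\pi^{2j}f,\cdot) \tag{3.6}$$
is balanced for every $f$. This Laurent series in $q^{-s}$ has finitely many negative terms, and it converges by Lemma 3.3. If $\Phi$ is $s$-balanced for arbitrarily large $s$, then $g_\Phi$ itself is balanced.

**Proposition 3.4.** *Let $n\le m$ be even. If $\Psi$ is $(2m+2-n)$-balanced, then $\Psi^\flat$ is $m$-balanced.*

*Proof.* Write $\delta\tau(\alpha)=cf$ and $\delta\tau(\beta)=c'k$. By Lemma 3.3 and (3.4), the series (3.6) for $\Psi^\flat$ at $s=m$ is a constant multiple of
$$\int\frac{|\operatorname{Res}(f,k)|^{-1/2}}{\#\mu_2(L')}\sum_\beta\Theta(\alpha,\beta)\,g_\Psi(k,\beta)\,dk,\qquad \Theta=\gamma\big(\tau(\alpha)\wedge\tau(\beta)\big)\,\mathbf 1_{cc'\in K^{\times2}}.$$
To justify inserting the indicator function, note that both expressions vanish if $c/c_0$ has odd valuation. Otherwise $cc'$ is a unit modulo squares, and scaling $k$ by units shows that all unit classes contribute equally.

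Grouping together the forms $\pi^{2j}k$ replaces $g_\Psi$ by its series (3.6) at $s=2m+2-n$. This series is balanced by hypothesis.

Now $\Theta$ is the average, over $\lambda\in K^\times/K^{\times2}$, of
$$\gamma\big(\tau(\alpha)\wedge\tau(\beta)\big)\,(c,c')\,(c,-\lambda)\,(c',\lambda).$$
Since $c$ and $c'$ are proportional to $N\alpha$ and $N\beta$, equations (3.1) and (3.5) show that this is a constant multiple of
$$\big(\alpha,-\lambda k(\theta)\big)_L\,\big(\beta,\lambda f(\xi)\big)_{L'}.$$
The sum over $\beta$ vanishes unless $\gamma_{L'}(\lambda f(\xi)k'(\xi))=1$. Applying (3.2) to the polynomial $\lambda fk$ gives
$$\gamma_L\big(-\lambda k(\theta)f'(\theta)\big)=\gamma_{L'}\big(\lambda f(\xi)k'(\xi)\big).$$
So every character of $\alpha$ that survives is balanced. ∎

## 4. Boxes of even size

**Theorem 4.1.** *If $n$ is even and $c_0\det M$ has even valuation, then $g_{\mathbf 1_{M,N}}(f,\cdot)$ is balanced for every $f$.*

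We abbreviate this function to $g$. A change of coordinates on $P$ with determinant $\lambda$ multiplies $f'(\theta)$ by $\lambda$ modulo squares. So the statement is independent of coordinates, and we may take
$$N=\mathcal Ot+\mathcal O,\qquad M=\mathfrak at+\mathfrak b,\qquad 2\in\mathfrak a\cap\mathfrak b.$$

Call an integral form *primitive* if its reduction is nonzero. Call it *simple* if its leading coefficient is a unit and its reduction is

- squarefree, when $M=N$;
- the square of a squarefree polynomial, when $M\ne N$.

The second case occurs only for even $q$.

### 4.1. Random enlargement of a box

**Proposition 4.2.** *Suppose that $g(k,\cdot)$ is balanced whenever $c_0k$ is simple, in every even degree. Then Theorem 4.1 holds for $(M,N)$.*

We use two lemmas over the residue field.

**Lemma 4.3.** *Let $u$ be even, and let $C$ be a uniformly random $u\times(u+2)$ matrix of binary linear forms over $\mathbb F_q$.*

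1. *With probability $1-O(q^{-u/3})$, $C$ has rank $u$ and no kernel vector of degree at most $u/3$.*
2. *The probability that $C$ has rank $u$, with maximal minors sharing a factor of degree at least $j$, is $O(q^{-2j})$.*
3. *The probability that $C$ has rank $u$ at every point is bounded below independently of $u$.*

*Proof.* We use Kronecker's normal form.

(1) A kernel vector of minimal degree $j$ has linearly independent coefficients. The expected number of such vectors is at most $q^{(j+1)(u+2)-(j+2)u}=q^{2j+2-u}$. If the rank is less than $u$, there are at least three minimal indices, and one of them is at most $u/3$.

(2) A common factor of degree exactly $j$ gives a $j$-dimensional space of row vectors whose images under the two coefficient matrices lie in a single $j$-dimensional space. The expected number of such pairs of spaces is $O(q^{j(u-j)+j(u+2-j)-2j(u+2-j)})=O(q^{-2j})$.

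(3) The sum of two equal Kronecker blocks has stabilizer $\mathrm{GL}_2$ in $\mathrm{GL}_u\times\mathrm{GL}_{u+2}$. Its orbit therefore has $\gg q^{2u(u+2)}$ elements. ∎

**Lemma 4.4.** *Let $x$ be a symmetric, respectively alternating, matrix of even size $n$ over $\mathbb F_Q[[\varpi]]$. Border it with $2l>n$ uniformly random rows and columns, keeping it symmetric, respectively alternating. Let $F$ be the resulting determinant, respectively Pfaffian. Then*
$$\Pr(\varpi\nmid F)=\rho+O(Q^{n-2l}),\qquad \Pr(\varpi^2\nmid F)=\rho'+O(Q^{n-2l}).$$
*Here $\rho=\prod_{i\ge1}(1-Q^{1-2i})$, and $\rho'/\rho$ is $1+Q^{-1}$, respectively $1+(Q-Q^{-1})^{-1}$.*

*Proof.* After splitting off an invertible block, we may assume that $x\equiv0$ and that $x$ has size $j\le n$. With probability $1-O(Q^{n-2l})$, the $j$ corresponding rows of the border are independent modulo $\varpi$. We can then split off an invertible block of size $2j$. Its Schur complement is a uniformly random matrix of size $2l-j$.

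For that matrix, $F$ is a unit when the corank modulo $\varpi$ is $0$. It has valuation $1$ with conditional probability $1-Q^{-1}$ when the corank is $1$, respectively $2$, and has larger valuation for larger corank. The standard counts of matrices by rank [Ma] give the result. ∎

*Proof of Proposition 4.2.* Fix an even $d\ge0$, and define $n_0=n$ and $n_{j+1}=n_j+d+2j$. Then $n_{j+1}=2n_j+2-n_{j-1}$, so Proposition 3.4 can be iterated along these sizes.

By Fourier inversion, applying $\flat$ twice, from size $n_{j+2}$ to size $n_j$, integrates a function over the boxes
$$y=\begin{pmatrix}x&0&w\\0&0&C\\w^\top&C^\top&z\end{pmatrix}. \tag{4.1}$$
Here $x$ is fixed, and $C$ has size $u\times(u+2)$ with $u=d+2j$.

Starting from an integral box $y_0=x$, make such enlargements repeatedly, with uniformly random integral entries. This gives boxes $y_l$ of size $n_{2l}$. Let $\mathcal G$ be the set of simple forms or the set of primitive forms. If $g(k,\cdot)$ is balanced whenever $c_0k\in\mathcal G$, then Proposition 3.4 shows that
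$$\Phi_{l,d}(x)=\mathbf 1_{M,N}(x)\Pr(\delta y_l\in\mathcal G)\quad\text{is }(n+d)\text{-balanced}. \tag{4.2}$$

These probabilities can be computed modulo $\pi$. If $M=N$, the matrices are uniformly random symmetric matrices of the prescribed shape. If $M\ne N$, they have the form $y'+\ell\varepsilon\varepsilon^\top$, where $y'$ is alternating, $\ell$ is a fixed linear form (possibly zero), and $\varepsilon$ is a constant vector. The adjugate of $y'$ is alternating, so the determinant is $\operatorname{Pf}(y')^2$. Also $y'$ is uniform of the same shape, with a corner determined by $x$. In this case we may therefore work with alternating matrices and Pfaffians.

*Step 1: primitive forms.* Take $\mathcal G$ to be the simple forms, and suppose that $\det x$ is primitive. Fix a large $l$ and let $d\to\infty$.

After reordering the basis, $y_l$ itself has the shape (4.1). Now $C$ is block triangular, and its $l$ diagonal blocks are independent and as in Lemma 4.3. With probability tending to $1$, the matrix $C$ has full row rank and its $2l$ minimal indices $r_i$ all exceed $d/3$.

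Let $h$ be the greatest common divisor of the maximal minors of $C$. It divides the product of the corresponding forms for the diagonal blocks. By Lemma 4.3, $\Pr(\deg h>J)\to0$ as $J\to\infty$, uniformly in $d$, and $\Pr(h=1)$ is bounded below in terms of $l$. None of this depends on $x$.

Condition on $C$ and put it in Kronecker form. Its kernel has a basis of vectors $(1,t,\dots,t^{r_i})$ in disjoint sets of coordinates. Let $p$ be the matrix of this basis. Then
$$\det y_l=\pm h^2\det\begin{pmatrix}x&wp\\p^\top w^\top&p^\top zp\end{pmatrix}. \tag{4.3}$$
The free entries of the border are independent uniform polynomials of degrees at most $r_i+1$ or $r_i+r_j+1$.

Let $F$ be the determinant, respectively Pfaffian, of this bordered matrix. Since $x$ is invertible over $\mathbb F_q(t)$, taking a Schur complement shows that $F$ is irreducible as a polynomial in the free entries.

Poonen's theorem [P, Theorem 3.4] states that a polynomial over $\mathbb F_q[t]$ which is squarefree over $\mathbb F_q(t)$ takes squarefree values with density equal to the product of the local densities. The degree bounds on the arguments may tend to infinity in any manner. In particular, square factors of large degree are negligible, so we may also impose conditions at $\infty$ and at the primes dividing $h$.

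Thus, for fixed $h$, the conditional probability that $\delta y_l$ is simple is either zero for every $x$, or tends to a product over the closed points of $\mathbb P^1$. Each factor is one of the two probabilities in Lemma 4.4. By that lemma, changing $x$ multiplies the product by $1+o(1)$ as $l\to\infty$, uniformly in $h$.

Along a subsequence of $d$, the functions $\Phi_{l,d}$ converge to a function $\Phi_l$ of $x$ modulo $\pi$. We have shown that $\Phi_l$ is positive on boxes with primitive determinant, and that the ratios of its values there tend to $1$ as $l\to\infty$.

Let $c_0f$ be primitive. Then (3.6) has no terms with $j<0$. The sum of the terms with $j>0$ tends to zero as $s\to\infty$, uniformly for $0\le\Phi\le\mathbf 1_{M,N}$. By (4.2), $g_{\Phi_l}(f,\cdot)$ is balanced. Normalizing $\Phi_l$ and letting $l\to\infty$ shows that $g(f,\cdot)$ is balanced.

*Step 2: all forms.* We may now take $\mathcal G$ to be the primitive forms. Fix $d$ and an arbitrary integral $x$.

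Suppose $y_l$ has corank $j$ over $\mathbb F_q(t)$. On the event in Lemma 4.3(1), the corank of $y_{l+1}$ is that of $y_l$ bordered by two rows and columns of uniform polynomials, with degree bounds exceeding $u/3$. For indeterminate entries, this corank is $\max(j-2,0)$. A minor witnessing this has degree at most $4$ in the new entries, so it vanishes with probability $O(q^{-u/3})$.

Since $u=d+4l$, the failure probabilities are summable. Almost surely only finitely many steps fail, and so the corank is eventually zero. Therefore $\Phi_{l,d}\to\mathbf 1_{M,N}$ as $l\to\infty$. By (4.2), $\mathbf 1_{M,N}$ is $(n+d)$-balanced for every even $d$, which proves the proposition. ∎

### 4.2. Simple resolvents

*Proof of Theorem 4.1.* Let $c_0k$ be simple. Then $g(k,\beta)$ counts the $\mathcal O[\xi]$-lattices that are self-dual for $A(e,e')=\operatorname{Tr}(\beta ee')$ and satisfy
$$A(e,e)\in\mathfrak a,\qquad A(e,\xi e)\in\mathfrak b\qquad\text{for all }e. \tag{4.4}$$

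*The case $M=N$.* Here $g(k,\cdot)$ is the indicator function of the unit classes in the unramified algebra $L'$. The characters that occur in it have $L'(\sqrt\kappa)/L'$ unramified. The norm form of such an extension, scaled by an element of even valuation, has Weil index $1$. Hence $\gamma_{L'}(\kappa k'(\xi))=\gamma_{L'}(k'(\xi))=1$, and Proposition 4.2 applies.

*The case $N=\frac12M$.* In coordinates where $M$ is standard, $\mathbf 1_{M,M}^\flat=\mathbf 1_{M,M/2}$. Apply the first case and Proposition 3.4 for every even $m\ge n$.

*The case $n=2$.* Suppose $x_{11},x_{22}\in M$. By Gauss's lemma, $x_{12}\in N$ if and only if $\det x$ lies in $N\cdot N$. So $\mathbf 1_{M,N}$ is $\mathbf 1_{M,M/2}$ multiplied by a function of the determinant, and the previous case applies.

*The general case $M\neq N$.* By Hensel's lemma, $\mathcal O[\xi]=\prod\mathcal O_i[t]/(k_i)$, where each $\mathcal O_i/\mathcal O$ is unramified and each $k_i$ is monic quadratic. Since $q$ is even, squares span $\mathcal O_i$ over $\mathcal O$. So (4.4) is equivalent to the corresponding conditions over the rings $\mathcal O_i$. Thus $g(k,\cdot)$ is a product of counts $g_i$ for boxes of size $2$. By the previous case, each character occurring in $g_i$ satisfies
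$$\gamma\big(\kappa_i\,c_0k_i'(\xi)\big)=1.$$

We may assume $g\ne0$. Each $k_i$ is then a unit multiple of some $x_{11}x_{22}-x_{12}^2$, so its middle coefficient is divisible by $\mathfrak a\cap\mathfrak b$. The same holds for every odd-degree coefficient of $w_i=c_0k/k_i$.

Since $A(e,\xi^{2j}e)=A(\xi^je,\xi^je)$, and similarly for $\xi^{2j+1}$, multiplying $\beta_i$ by the unit $w_i(\xi)$ preserves (4.4). Thus $g_i(\beta_i)\le g_i(\beta_iw_i(\xi))$, and applying this twice gives equality. Hence $(\kappa_i,w_i(\xi))=1$.

In the $i$th factor, $k'(\xi)=c_0^{-1}k_i'(\xi)w_i(\xi)$. Using (3.2) for $k$ and for each $c_0k_i$, we get
$$\gamma_{L'}\big(\kappa k'(\xi)\big)=\prod_i\gamma\big(\kappa_i\,c_0k_i'(\xi)\big)\,\big(\kappa_i,w_i(\xi)\big)=1.$$
Proposition 4.2 completes the proof. ∎

## 5. Boxes of odd size

Let $n=2r+1$, and choose coordinates in which $M$ is standard. This does not change the base orbit: a change of coordinates multiplies $(t-\theta)/f'(\theta)$ by a scalar and an $(n-1)$st power.

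Write $H^1=L^{N=1}/(L^{N=1})^2$. For $\alpha\in H^1$, let $x$ be $\tau(\alpha/f'(\theta))$, in a basis for which $\delta x=f$. For $m=n+2l+1$, put
$$Z^N(\alpha)=\sum_{E}\operatorname{vol}(E)^m\,\mathbf 1_{M,N}(x|_E),\qquad I(\alpha)=\int_{k(\theta)\in\alpha L^{\times2}}\frac{g\big(k,f(\xi)k'(\xi)\big)}{|\operatorname{Res}(f,k)|^{1/2}}\,dk.$$
Here $g$ is the count of Section 4 in size $m$, with $c_0=1$. Put $N^*=\frac\nu2N$. The symbol $\doteq$ will mean equality up to a positive factor depending only on $K$, $n$ and $m$.

**Lemma 5.1.** $\displaystyle|\nu|^{-m(m-1)/2}Z^{N^*}(\alpha)\doteq\sum_{\alpha'\in H^1}(\alpha,\alpha')_L\,I(\alpha')$.

*Proof.* Apply Lemma 3.3 and (3.4) to $\Psi=\mathbf 1_{M,N}$, for which $\Psi^\flat=|\nu|^{-m(m-1)/2}\mathbf 1_{M,N^*}$.

When $\alpha=1$, the box $x$ vanishes on an $r$-dimensional subspace, so $x(\xi)$ is Witt equivalent to $\langle f(\xi)\rangle$. By (3.1) and (3.5), for every $\alpha\in H^1$,
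$$\gamma\big(x\wedge\tau(\beta)\big)=\big(\alpha,k(\theta)\big)_L\,\gamma_{L'}\big(\beta f(\xi)\big).$$
Sum over $\beta$ using Theorem 4.1 and (3.3), noting that $(\#H_k)^{1/2}\doteq\#\mu_2(L')$. The left side of the lemma becomes
$$\int\big(\alpha,k(\theta)\big)_L\,\frac{g\big(k,f(\xi)k'(\xi)\big)}{|\operatorname{Res}(f,k)|^{1/2}}\,dk.$$

Modulo squares, $\tau(f(\xi)k'(\xi))$ has determinant $\pm\operatorname{Res}(f,k)\,k$. So the integrand vanishes unless $Nk(\theta)$ has even valuation. In that case the class of $k(\theta)$ is uniquely $\epsilon\alpha'$, with $\epsilon$ a unit class of $K$ and $\alpha'\in H^1$. Scaling $k$ by units shows that all $\epsilon$ contribute equally. ∎

**Lemma 5.2.** $(\#H^1)^{1/2}I(\alpha)\doteq|\nu|^{-(l+1)(m-1)}Z^N(\alpha)$.

*Proof.* Consider the boxes (4.1) on $X\oplus U\oplus W$, where $X=K^n$ and $C$ is now the fixed $l\times(l+1)$ Kronecker block with kernel $p=(1,t,\dots,t^l)$. The unipotent group of the flag $U\subset U\oplus X$ acts on the pairs $(w,z)$ and preserves Lebesgue measure. We integrate, over the quotient, the number of lattices of volume $1$ on which $y$ is integral. We do this in two ways.

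*First computation.* The subgroups $\operatorname{Hom}(X,U)$ and $\operatorname{Hom}(W,U)$ act freely by translations. A dimension count shows that their invariants are $wp$ and $\zeta=p^\top zp$. The group $\operatorname{Hom}(W,X)$ adds to $wp$ the product of $x$ with an arbitrary polynomial vector of degree at most $l$.

By the division algorithm, each orbit thus has a unique representative with $wp=Ae$, where $e\in X\cong L$ is constant. The quotient measure is $\doteq|f_0|^{l+2}de\,d\zeta$.

Over $K(t)$, the box $y$ is the sum of a hyperbolic form, the form $x$, and $\langle-k/f\rangle$, where
$$\frac kf=\operatorname{Tr}\frac{\alpha e^2}{f'(\theta)(t-\theta)}-\zeta.$$
Hence $\det y=\pm k$ and $k(\theta)=\alpha e^2$. Differentiating $-k/f$ at $\xi$ shows that $y$ has class $-f(\xi)k'(\xi)$. The sign does not affect $g$.

The map $(e,\zeta)\mapsto k$ is generically $\#\mu_2(L)$-to-one onto the domain of $I(\alpha)$. Writing $k=k_1-f\zeta$ with $\deg k_1<n$, we have
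$$dk=|f_0|^{2l+2}dk_1\,d\zeta,\qquad dk_1\doteq|f_0|^{(n+1)/2}|Nk(\theta)|^{1/2}de.$$
Since $\operatorname{Res}(f,k)=f_0^mNk(\theta)$, the quotient measure is $\doteq|\operatorname{Res}(f,k)|^{-1/2}dk$. The integral is therefore $\doteq\#\mu_2(L)\,I(\alpha)\doteq(\#H^1)^{1/2}I(\alpha)$.

*Second computation.* The unipotent group is transitive on the lattices with given graded pieces $E_X,E_U,E_W$. Let their volumes be $\mathsf x,\mathsf u,\mathsf w$, with product $1$. The pairs $(w,z)$ integral on $E_X\oplus E_U\oplus E_W$ have volume
$$|\nu|^{-n(l+1)-l(l+1)/2}\,\mathsf x^{-2(l+1)}\,\mathsf w^{-2(n+l+2)}.$$
The stabilizer of this lattice has volume $\mathsf u^{n+l+1}\,\mathsf x\,\mathsf w^{-n-l}$. Dividing and summing, we find that the integral equals
$$|\nu|^{-n(l+1)-l(l+1)/2}\,Z^N(\alpha)\,\Sigma(N),\qquad \Sigma(N)=\sum(\mathsf u^{l+1}\mathsf w^l)^3.$$
The last sum is over the pairs with $C(E_U,E_W)\subseteq N$, modulo $(E_U,E_W)\sim(\pi^{-1}E_U,\pi E_W)$. It is positive. It is finite because $I(\alpha)$ is finite, by Lemma 3.2.

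A change of coordinates on $P$ carries $C$ to an isomorphic block. It therefore multiplies $\Sigma$ by a positive character of $\mathrm{GL}_2(K)$. Evaluating this character on scalars gives $\Sigma(N)\doteq|\nu|^{-3l(l+1)/2}$, and the lemma follows. ∎

*Proof of Theorem 2.3 in characteristic different from $2$.* Let $\mathcal R$ be the unitary Fourier transform on $H^1$, so that $\mathcal R^2=1$. The two lemmas give
$$\mathcal RZ^N=C\,|\nu|^{-r(m-1)}Z^{N^*},$$
where $C>0$ is independent of $N$. Replacing $N$ by $N^*$ replaces $\nu$ by $4/\nu$. Applying the identity twice therefore shows that $C=|2|^{r(m-1)}$.

Both sides are now Laurent series in $q^{-m}$ that agree for all large even $m$. Comparing coefficients gives
$$\mathcal R\,g^{2,1}_{M,N,\mathfrak e}=|\nu/2|^r\,g^{2,1}_{M,\,(\nu/2)N,\,(\nu/2)^r\mathfrak e}.$$

For a general type, divide the bilinear part by $b$. This identifies $g^{a,b}_{M,N,\mathfrak e}$ with $g^{2,1}_{M,\,N/b,\,\mathfrak e/b^r}$ and replaces $\nu$ by $b^2\nu$. The transform of §2.2 is $|a/b|^r\mathcal R$. Substituting gives the theorem. ∎

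## 6. Passage to characteristic 2

Let $K=\mathbb F_q((\pi))$ with $q$ even. Let $K_i$ be obtained from the unramified extension of $\mathbb Q_2$ with residue field $\mathbb F_q$ by adjoining a root $\pi$ of $\pi^{2i}=2$. Then $\mathcal O_{K_i}/\pi^{2i}=\mathcal O_K/\pi^{2i}$.

We say that $y_i\in K_i$ *converges* to $y\in K$ if, after multiplication by a fixed power of $\pi$, these elements are integral and eventually agree modulo any given power of $\pi$. We use three elementary facts.

- Limits respect the ring operations, and every bounded sequence has a convergent subsequence.
- By Hensel's lemma, convergent sequences lift through a polynomial map with convergent coefficients at any point where the limiting map is smooth.
- Lattices and test functions, on an affine space or a smooth hypersurface, are defined modulo a power of $\pi$. They therefore have counterparts over $K_i$ for large $i$, with the same integrals.

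Choose $f_i\to f$, and lift $M$, $N$ and $\mathfrak e$. By the first two facts, the irreducible factors of $f$ lift to those of $f_i$ for large $i$. Convergence in $L_i=K_i[t]/(f_i)$ is measured in the power basis. Since the discriminants have bounded valuation, boundedness in this basis is equivalent to boundedness under all embeddings of $L_i$.

### 6.1. Odd size

For the types $(1,0)$, $(0,1)$ and $(0,0)$, take $(a_i,b_i)=(1,2)$, $(2,1)$ and $(\pi^i,\pi^i)$ respectively. Then $a_ib_i=2$ and $(a_i,b_i)\to(a,b)$. Let $g_i$ and $g$ be the corresponding lattice counts.

**Lemma 6.1.** *Suppose $u_i\to u$ in the groups $T_{b_i^2}$ and $u_i'\to u'$ in the groups $T_{a_i^2}$. Then, for large $i$,*
$$\langle u_i,u_i'\rangle=\langle u,u'\rangle\qquad\text{and}\qquad g_i(u_i)=g(u).$$
*Moreover, the classes in the support of $g_i$ have representatives bounded independently of $i$.*

*Proof.* The limiting conic (2.1) is smooth, so its points lift. Conversely, a sequence of points can be scaled to be primitive, and a subsequence then converges to a point. This proves the first equality.

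Fix a lattice $E_0$ of determinant $\mathfrak e$. Let $y_i$ be boxes with resolvent $f_i$ that are integral on $E_0$. A subsequence converges to a box with resolvent $f$. By the surjectivity and smoothness in Lemma 2.1, along this subsequence
$$y_i=x_{v_i}[\gamma_i'],\qquad\text{with }v_i\text{ and }\gamma_i'\text{ convergent}.$$
This proves the assertion about supports.

Now suppose that $x_{u_i}$ is integral on $\gamma_iE_0$, where $\det\gamma_i=1$. Apply the preceding paragraph to $y_i=x_{u_i}[\gamma_i]$. By Lemma 2.1, $\gamma_i=m_{z_i}\gamma_i'$ with $u_i*\phi(z_i)=v_i$. So $z_i^2+a_iz_i$ is bounded, and hence so are $z_i$ and $\gamma_i$.

It follows that all lattices counted by $g_i(u_i)$ lie between $\pi^jE_0$ and $\pi^{-j}E_0$ for a fixed $j$. Integrality on these finitely many lattices is decided modulo a fixed power of $\pi$. Since $x_{u_i}\to x_u$, the counts eventually agree. ∎

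*Proof of Theorem 2.3 in characteristic $2$.* Fix $u'$, and lift it to $u_i'\to u'$. Put $G=g\cdot\langle\cdot,u'\rangle$ and $G_i=g_i\cdot\langle\cdot,u_i'\rangle$. Choose a test function $\Phi$ on $T_{b^2}(K)$ with
$$G(u)=\int_{T_b}\Phi\big(u*\phi(z)\big)\,dz.$$
Let $\Phi_i$ be its counterpart over $K_i$, and define $G_i'$ from $\Phi_i$ by the same integral.

For bounded $u$, only uniformly bounded $z$ contribute to this integral. So whenever $u_i\to u$, we have $G_i'(u_i)=G(u)$ for large $i$. By Lemma 6.1, the same is true of $G_i$. Both functions are supported on classes with uniformly bounded representatives. Passing to convergent subsequences shows that $G_i=G_i'$ for all large $i$.

By (2.2), for large $i$,
$$\hat g(u')=\int\Phi=\int\Phi_i=\hat g_i(u_i').$$
Section 5 identifies the last expression as $|\nu|^r$ times the count of the opposite type at $u_i'$. By Lemma 6.1 for that type, this count equals the one over $K$ at $u'$. ∎

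This completes the proofs of Theorems 1.1 and 1.3.

### 6.2. Even size

*Proof of Theorem 1.4.* The number $h(\alpha)$ is a product of local lattice counts $g(\alpha)$, each with $c_0$ a generator of $\mathfrak e^2\det M$. It suffices to prove that $g(\alpha)=g(\alpha f'(\theta))$.

The argument of Lemma 6.1 applies to the boxes $\tau(\alpha)$. A cyclic vector for the limit identifies a convergent sequence of boxes with a convergent sequence $\tau(\alpha_i)$. An isomorphism between two such boxes is multiplication by a square root of the ratio of their parameters, and so is bounded. Thus $g_i(\alpha_i)=g(\alpha)$ for large $i$ whenever $\alpha_i\to\alpha\in L^\times$.

Square classes have representatives of bounded valuation. By compactness, there is therefore a $j$ such that $g_i$ is invariant under $1+\pi^j\mathcal O_{L_i}$ for all large $i$.

Let $(\kappa_i,\cdot)$ be characters occurring in $g_i$. By the duality of the unit filtration under the Hilbert symbol, we may take $\kappa_i=1+4u_i$ with $u_i$ bounded. Pass to a subsequence along which $u_i\to u$. Theorem 4.1 and (3.2) give
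$$\frac{\gamma_{L_i}(\kappa_i)}{\gamma_{L_i}(1)}\,\big(\kappa_i,f_i'(\theta)\big)=1.$$
The first factor is the Weil index of $\kappa_iX^2-Y^2$. Substituting $Y=X+2Z$ shows that it is the index of $u_iX^2-XZ-Z^2$. This form has bounded coefficients and unit discriminant, so its index is the phase of a Gauss sum of bounded size.

On $K$, take $\psi(y)=(-1)^{\operatorname{Tr}\operatorname{res}(y\,d\pi)}$. This character is unramified and trivial on squares. On $K_i$, take an unramified character agreeing with it on $\pi^{-2i}\mathcal O/\mathcal O$. For large $i$, the Gauss sum is then the integral of
$$\psi\big(\operatorname{Tr}(uX^2+XZ+Z^2)\big)$$
over a large lattice in $L^2$. The term $Z^2$ contributes nothing. Integrating over $Z$ confines $X$ to a small lattice on which the remaining integrand is $1$. The sum is therefore positive, and the index is $1$.

It follows that, for large $i$, every character occurring in $g_i$ is trivial on $f_i'(\theta)$. Hence $g_i(\alpha_if_i'(\theta))=g_i(\alpha_i)$, and taking the limit proves the theorem. ∎
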